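\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ghat}{\widehat{\g}}
\newcommand{\gt}{\widetilde{\g}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\se}{\mathsf{e}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\sk}{sk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
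\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Positivity of the Langlands branching rules]{Positivity of the Langlands branching rules for quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Langlands dual part of the character of any
finite-dimensional representation of an untwisted quantum affine algebra is
the character of an actual representation of the Langlands dual quantum affine
algebra. This was conjectured by Frenkel and Hernandez. We also prove the
corresponding statement in the opposite direction, from twisted to untwisted
types. The proof expresses the dual character as a trace in a basis of theta
functions, and shows that every term of this trace is the character of a
representation.
\end{abstract}

\maketitle

\section{Introduction}

Fix a simple Lie algebra $\g$ with set of Dynkin nodes $I$, labels $r_i$ and
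lacing number $r=\max r_i$. Its weight lattice $P$ contains a copy $P'$ of the
weight lattice $P^L$ of the Langlands dual algebra ${}^L\g$, in which
$(r/r_i)\omega_i$ corresponds to the fundamental weight $\check\omega_i$. Let
$$\Pi:\Z[P]\to\Z[P^L]$$
be the map which erases the weights outside $P'$ and reads the others in
$P^L$. Frenkel and Hernandez \cite{FH1} studied the effect of $\Pi$ on the
characters of $\g$-modules. By theorems of Littelmann \cite{L} and McGerty
\cite{M}, it takes them to characters of ${}^L\g$-modules.

The question behind \cite{FH1} was an affine one. The deformed
$\mathcal W$-algebras of \cite{FR1} suggest a relation between the
finite-dimensional representations of the quantum affine algebra $U_q(\ghat)$
and those of $U_t({}^L\ghat)$. Here ${}^L\ghat$ has the transposed affine
Cartan matrix, so it is twisted when $r>1$. Two conjectures on characters were
made in \cite{FH2}. According to \cite[Conjecture 2.2]{FH2}, if $V$ is a simple
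$U_q(\ghat)$-module of highest weight $\lambda\in P'$, then $\Pi(\chi(V))$
contains the character of a simple $U_t({}^L\ghat)$-module of highest weight
$\Pi(\lambda)$. According to the stronger \cite[Conjecture 2.4]{FH2}, the whole
of $\Pi(\chi(V))$ is a character:
\begin{equation}\label{branching}
\Pi(\chi(V))=\sum_W m_{V,W}\,\chi^L(W),\qquad m_{V,W}\in\Z_+,
\end{equation}
where $W$ runs over simple finite-dimensional $U_t({}^L\ghat)$-modules.

\medskip

In this paper we prove \eqref{branching} for {\em every} $\g$ and {\em every}
finite-dimensional $V$, and hence both conjectures. We also prove the analogous
statement from $U_t({}^L\ghat)$ to $U_q(\ghat)$, and a version for the weights
divisible by an arbitrary multiple $\ell$ of $r$.

The first conjecture was proved for Kirillov--Reshetikhin modules and their
irreducible tensor products in \cite{FH2}. Guo, Li and Wang \cite{GLW} proved
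both conjectures for snake modules of type $B_n$, and pointed out that in
general \eqref{branching} was unknown even for Kirillov--Reshetikhin modules.
The result in finite type does not imply \eqref{branching}, because a simple
$U_t({}^L\g)$-module usually does not extend to $U_t({}^L\ghat)$.

\medskip

The reason for the positivity is as follows. Reduce the spectral parameters in
the $q$-character of $V$ modulo $q^{2r}$, and let $f$ be the result. It lies in
a ring which is free over the group ring of the weight lattice of the
simply-laced algebra $\gt$ of which ${}^L\ghat$ is a twist. The shift $\sigma$
of the spectral parameter by $q^2$ acts on this ring. We observe that
$\Pi(\chi(V))$ is the {\em trace} of the operator $\sigma^{-1}\circ f$. We
compute this trace in a basis of theta functions which is permuted by $\sigma$,
and we show that all matrix coefficients of $f$ in this basis are sums of
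characters of the quantum affine algebra of $\gt$. A theorem of Negu\c{t} and
Wang \cite{NW} then gives representations of $U_t({}^L\ghat)$. The construction
is made at the level of characters. We do not obtain a functor, and we do not
treat the interpolating $(q,t)$-characters of \cite{FH2}.

Several tools come from earlier work. The periodic characters are modelled on
the $q$-characters at roots of unity of \cite{FM}. Our description of simple
modules is a geometric form of Negu\c{t}'s description by residues \cite{Ne},
in the spirit of Nakajima's construction \cite{Na}. The contraction formula is
modelled on the Coulomb branch formula of \cite{MPS} and on the use of
intersection cohomology in \cite{MR}. The wall-crossing formalism is that of
\cite{KS,Br}, and theta functions were introduced for cluster algebras in
\cite{GHKK}. We prove the versions that we need. The main new points are the
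trace formula (Lemma \ref{trace}) and the positivity of the wall-crossing
factors with respect to characters of a quantum affine algebra (Proposition
\ref{wall}).

\medskip

Section \ref{statement} contains the statements and the trace formula. In
Section \ref{thin} we attach generating series to coloured quivers and relate
them to $q$-characters. In Section \ref{wc} we study their dependence on the
stability condition. In Section \ref{theta} we construct the theta functions
and prove the main theorem. The opposite direction is treated in Section
\ref{reverse}.

\section{Duality of characters for quantum affine algebras}\label{statement}

The parameters $q,t\in\C^\times$ are not roots of unity and are otherwise
arbitrary. All modules are of type $1$. We write $C$ for the Cartan matrix of
$\g$ and $b_{ij}=r_iC_{ij}=b_{ji}$. The ordinary character of a module is
denoted by $\chi$, or by $\chi^L$ in the dual case.

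\subsection{Statements}

\begin{thm}\label{main}
For every finite-dimensional $U_q(\ghat)$-module $V$ there is a
finite-dimensional $U_t({}^L\ghat)$-module $W$ such that
$\chi^L(W)=\Pi(\chi(V))$.
\end{thm}

\begin{cor}\label{dual}
If $V$ is simple of highest weight $\lambda\in P'$, there is a simple
$U_t({}^L\ghat)$-module $V^L$ of highest weight $\Pi(\lambda)$ such that
$\Pi(\chi(V))-\chi^L(V^L)$ has non-negative coefficients.
\end{cor}

Indeed, $(r/r_i)\alpha_i$ corresponds to the $i$th simple root of ${}^L\g$. So
$\Pi(\lambda)$ is a maximal weight of $W$, and we take the composition factor
in which it occurs.

For $\g$ of type $B_n,C_n,F_4,G_2$, let $\gt$ be of type
$A_{2n-1},D_{n+1},E_6,D_4$ respectively. For $r=1$ let $\gt=\g$. The set
$\widetilde I$ of nodes of $\gt$ has a diagram automorphism $\nu$ of order $r$
with $\widetilde I/\nu=I$, the orbit over $i$ having $r_i$ elements. The
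algebra ${}^L\ghat$ is the twisted affine algebra of $(\gt,\nu)$. Let
$\widetilde P=\bigoplus_k\Z\varpi_k$ be the weight lattice of $\gt$, and
$\widetilde U_t$ its untwisted quantum affine algebra. Negu\c{t} and Wang
proved that the folding map of \cite{H} takes $t$-characters of simple modules
to twisted $t$-characters of simple modules. We use the following consequence.

\begin{thm}[\cite{NW}]\label{fold}
Let $\widetilde L$ be a simple finite-dimensional $\widetilde U_t$-module whose
highest monomial has spectral parameters in $t^\Z$. The character of the simple
$U_t({}^L\ghat)$-module with the folded highest monomial is the image of
$\chi(\widetilde L)$ under $\varpi_k\mapsto\check\omega_i$, for $k$ over $i$.
\end{thm}

Now fix a positive multiple $\ell$ of $r$. Put $\ell_i=\ell/r_i$ and
$P_\ell=\bigoplus_i\ell_i\Z\omega_i$, so that $P_r=P'$.

\begin{thm}\label{general}
Let $V$ be a finite-dimensional $U_q(\ghat)$-module. Then
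$\sum_{\lambda\in P_\ell}\dim V_\lambda\,e^\lambda$ is the image under
$\varpi_k\mapsto\ell_i\omega_i$ of the character of a finite-dimensional
$\widetilde U_t$-module. This module may be taken to be a direct sum of tensor
products of modules $\widetilde L$ as in Theorem \ref{fold}.
\end{thm}

Theorem \ref{main} follows from the case $\ell=r$ and Theorem \ref{fold}.

\subsection{Reminder on $q$-characters}\label{reminder}

We refer to \cite{CP,FR2,HL}. Choose $\pi_i\in\Z/2$ with
$\pi_i-\pi_j\equiv b_{ij}$ for adjacent $i,j$. We use the quiver of \cite{HL},
with reversed arrows:
$$X_\g=\{(i,a)\in I\times\Z\mid a\equiv\pi_i\},\qquad
(i,a)\to(j,a-b_{ij})\quad\text{whenever }b_{ij}\ne0 .$$
Let $B(x,y)$ be the number of arrows $x\to y$ minus the number of arrows
$y\to x$.

A {\em line} is a subset $\{i\}\times(a+2r_i\Z)$ of $X_\g$. We picture $a$ as a
height, so that the arrows of a line point downwards. Two lines are adjacent if
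an arrow joins them. The graph of lines is the Dynkin diagram of $\gt$, and we
index the lines by $\widetilde I$. Between two consecutive vertices
$(i,a\pm r_i)$ of a line there is a {\em gap} $g$, to which we attach the
variable $Y_g=Y_{i,q^a}$.

Let $\M$ be the group of Laurent monomials in the $Y_g$. A monomial stands for
a loop weight $(\psi_i(u))_{i\in I}$, to whose $i$th component $Y_{i,q^a}$
contributes the factor $q^{r_i}(u-q^{a-r_i})/(u-q^{a+r_i})$. For $n\in\M$ and
$x=(i,a)$, let $n(x)$ be the order of the pole of $\psi_i$ at $q^a$. Thus
\begin{equation}\label{pole}
n(x)=(\text{exponent of $n$ at the gap under }x)-(\text{exponent of $n$ at the gap over }x).
\end{equation}
For $y=(j,b)$, the monomial $A_y^{-1}=A_{j,q^b}^{-1}\in\M$ has components
$R_{ij}(u,q^b)$, where
$$R_{ij}(u,u')=\frac{q^{-b_{ij}}u-u'}{u-q^{-b_{ij}}u'} .$$
Hence $A_y^{-1}(x)=B(y,x)$. We write $A^{-d}=\prod_xA_x^{-d_x}$.

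For each $m\in\M$ there is a simple module $L(m)$ of highest loop weight $m$.
It is finite-dimensional if and only if $m$ is dominant. Every simple
finite-dimensional module is a tensor product of spectral shifts of such
modules. Spectral shifts do not change $\chi$, and the composition factors of a
tensor product of modules $L(m)$ are again of this form. So it suffices to
prove Theorem \ref{general} for $V=L(m)$ with $m\in\M$ dominant.

We write $\widetilde\M$ and $\widetilde L(\mu)$ for the same objects attached
to $\widetilde U_t$.

\subsection{A trace formula}

Let $\sigma(i,a)=(i,a+2)$ and $\tau=\sigma^\ell$. A bar denotes reduction
modulo $\tau$. Thus $\overline X_\g$ is a union of cycles, a line over $i$
giving a cycle of length $\ell_i$, and $\Mb$ is the group of monomials in the
variables $\overline Y_g=\overline Y_{\tau g}$. Formula \eqref{pole} defines a
homomorphism $\dv$ from $\Mb$ onto the lattice
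$$\Lambda=\{p:\overline X_\g\to\Z\mid p\text{ has sum zero on each cycle}\}.$$
We identify its kernel with $\widetilde P$, by letting $e^{\varpi_k}$ be the
product of the $\overline Y_g$ on the cycle $k$. The weight map $\wt:\Mb\to P$
has kernel $(\sigma-1)\Mb$ and sends $e^{\varpi_k}$ to $\ell_i\omega_i$.
Therefore
\begin{equation}\label{crit}
\wt(n)\in P_\ell\iff\dv(n)\in(\sigma-1)\Lambda .
\end{equation}
Moreover $\sigma-1$ is injective on $\Lambda$, since a $\sigma$-invariant
function is constant on each cycle.

The {\em depth} of a monomial is the linear function of its weight which equals
$1$ on each $A_x^{-1}$. Let $\A$ be the ring of formal $\Q$-linear combinations
of elements of $\Mb$ having finitely many terms of depth $\le N$ for each $N$.
For $f\in\A$ and $p\in\Lambda$, let $f_p\in\A_p$ be the sum of the terms with
divisor $p$. Let $\A^+$ be the set of series
$\sum_{d\ne0}c_d\overline A{}^{-d}$. Finally, let $n_p$ be the monomial with
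divisor $p$ whose least exponent on each cycle is $0$. Then $\A_p=\A_0n_p$ and
$\sigma n_p=n_{\sigma p}$.

\begin{lem}\label{trace}
Let $\vartheta_p\in n_p(1+\A^+)$, $p\in\Lambda$, satisfy
$\sigma\vartheta_p=\vartheta_{\sigma p}$. For $f\in\Z[\Mb]$ write
$f\vartheta_p=\sum_{p'}c_{p',p}\vartheta_{p'}$ with $c_{p',p}\in\A_0$. Then the
part of $\wt(f)$ supported on $P_\ell$ is
\begin{equation}\label{tr}
\sum_{p\in\Lambda}\wt(c_{\sigma p,p}),
\end{equation}
and this sum is finite in bounded depth.
\end{lem}

\begin{proof}
Write $fn_p=\sum K_{p',p}n_{p'}$ and $\vartheta_p=\sum\Theta_{p',p}n_{p'}$, so
that $c=\Theta^{-1}K\Theta$. We have $\wt(K_{\sigma p,p})=\wt(f_{\sigma p-p})$.
By \eqref{crit} and the injectivity of $\sigma-1$, the required part of
$\wt(f)$ is $\sum_p\wt(K_{\sigma p,p})$.

Multiply the $(p',p)$ entries of $K$ and $\Theta^{\pm1}$ by $n_{p'}/n_p$. The
resulting series have depth bounded below uniformly, and for each $N$ they have
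terms of depth $\le N$ only when $p'-p$ lies in a finite set. Also
$\wt(n_{\sigma p})=\wt(n_p)$. Since $\sigma-1$ is injective, the sum
$$\sum_{p,p',p''}\wt\big((\Theta^{-1})_{\sigma p,p''}K_{p'',p'}\Theta_{p',p}\big)$$
is therefore finite in bounded depth. It equals \eqref{tr}. As
$\wt(\Theta_{p',p})=\wt(\Theta_{\sigma p',\sigma p})$, summing first over $p$
gives $\sum_{p'}\wt(K_{\sigma p',p'})$.
\end{proof}

\noindent{\bf Example.} Let $\g=B_n$ and $\ell=2$. Then $\Lambda=\Z$ and
$\sigma=-1$. We may take for $\vartheta_{\pm1}$ the periodic $q$-characters of
two spin representations whose spectral parameters differ by $q^2$, and
$\vartheta_{\pm k}=\vartheta_{\pm1}^k$. The product $\vartheta_1\vartheta_{-1}$
is the character of the exterior algebra of $\C^{2n}$, a sum of fundamental and
trivial $\widetilde U_t$-modules. For the tensor square of the spin
representation we have $f=\vartheta_1^2$. Only $p=-1$ contributes to
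\eqref{tr}, and the dual representation is this exterior algebra.

\subsection{Strings}

A {\em cut} $\bs$ is a choice of one $\tau$-orbit of gaps on each line. It
divides a line over $i$ into {\em strings} of $\ell_i$ consecutive vertices. We
extend $B$ and $n(x)$ additively to sets of vertices.

\begin{lem}\label{strings}
The set of strings, with the form $B$, may be identified with $X_{\gt}$. For
$n\in\M$, the function $S\mapsto n(S)$ is then that of the monomial of
$\widetilde\M$ obtained from $n$ by erasing the variables outside the cut.
\end{lem}

\begin{proof}
Let $i,j$ be adjacent. The variables over $j$ in $A_{i,q^a}^{-1}$ are the
$Y_{j,q^{a+c}}$ with $c=C_{ji}+1,C_{ji}+3,\dots,-C_{ji}-1$. Put
$s=\min(r_i,r_j)$. When $(i,a)$ runs over a string $S$, the number $a+c$ runs
over $\ell/s$ consecutive terms of a progression of step $2s$. So on each line
adjacent to that of $S$, the monomial $A^{-S}$ is a product over consecutive
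gaps, one in each $\tau$-orbit. By \eqref{pole}, on this line
\begin{equation}\label{attach}
B(S,\cdot)\text{ is $1$ at one vertex $x$, is $-1$ at $\tau^{-1}x$, and is $0$ elsewhere.}
\end{equation}
On the strings of its own line, $B(S,\cdot)$ is $\pm1$ at $\tau^{\mp1}S$ and
$0$ elsewhere. Since the graph of lines is a tree, the strings can be numbered
line by line so as to give $X_{\gt}$. The second assertion follows from
\eqref{pole}.
\end{proof}

\section{Thin representations of coloured quivers}\label{thin}

\subsection{Generating series}

\begin{defi}
A {\em datum} $D$ consists of a set $X$ of colours, numbers $a(x,y)\in\Z_+$ and
parities $\varepsilon(x)\in\{0,1\}$. We put $B(x,y)=a(x,y)-a(y,x)$. A colour is
{\em fermionic} if $a(x,x)+\varepsilon(x)$ is odd, and {\em bosonic} otherwise.
A {\em framing} is a pair $w=(w^+,w^-)$ of functions $X\to\Z_+$. Its {\em net
value} is $m=w^+-w^-$.
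\end{defi}

We regard $X_\g$ as a datum with $\varepsilon=1$. A {\em vector} is a finitely
supported $d:X\to\Z_+$. Functions of colours are extended additively to
vectors, and $Bd$ is the function $B(d,\cdot)$.

Let $\Gamma_d$ be the quiver with $d_x$ vertices of colour $x$, and with
$a(x,y)$ arrows from each vertex of colour $x$ to each {\em other} vertex of
colour $y$. The quiver $\widehat\Gamma_d$ has one more vertex $\infty$, with
$w^+(x)$ arrows to, and $w^-(x)$ arrows from, each vertex of colour $x$. The
group $\mathfrak S_d=\prod\mathfrak S_{d_x}$ acts on both. For a representation
$H$ of this group, $H^\varepsilon$ is the isotypic part for the character
$\prod\mathrm{sgn}_x^{\varepsilon(x)}$.

We only consider representations of dimension one at every vertex. So the space
$\Rep(\Gamma)$ has one coordinate for each arrow, and the group of changes of
basis modulo scalars is a torus $\mathbb T$. A set of vertices is {\em closed}
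for a representation if no non-zero arrow leaves it.

A {\em stability} is a map $\theta$ from $X$ to some $\R^s$, ordered
lexicographically. Two stabilities may be concatenated to a stability
$(\theta,\eta)$. A vector is {\em null} if $\theta(d)=0$, and $\theta$ is {\em
generic} if only $0$ is null. On $\widehat\Gamma_d$ we put
$\theta(\infty)=-\theta(d)$. A representation of $\widehat\Gamma_d$, or of
$\Gamma_d$ for null $d$, is semistable (resp.\ stable) if $\theta\le0$ (resp.\
$\theta<0$) on all proper non-empty closed sets. On a given finite quiver we
can replace $\theta$ by an integer-valued function with the same signs.

For generic $\theta$, the moduli space $M^\theta(\widehat\Gamma_d)$ of stable
representations is a smooth toric variety, possibly empty. It is projective
over the affine cone $\N_0(\widehat\Gamma_d)=\Rep(\widehat\Gamma_d)/\!/\mathbb T$,
and it has no odd cohomology \cite{HS}. With complex coefficients, put
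$$H_!(M)=\mathrm{Im}\big(H_c^*(M)\to H^*(M)\big),\qquad
Z^\theta_w=\sum_d\dim H_!\big(M^\theta(\widehat\Gamma_d)\big)^\varepsilon\,y^d .$$
Let $M_{\rm nil}\subset M$ be the fibre over the vertex of the cone. Scaling
the arrows contracts the cone, so
\begin{equation}\label{cone}
H^*(M)=H^*(M_{\rm nil}),\qquad H_c^*(M)=H^*_{M_{\rm nil}}(M).
\end{equation}

We denote by $\kappa$ any stability which is negative on all colours. A
representation is $\kappa$-stable if and only if every vertex is reached from
$\infty$ by a path of non-zero arrows.

\subsection{Simple modules}

Put $\varphi_x=1+y_x$ for fermionic $x$, and $\varphi_x=(1-y_x)^{-1}$ for
bosonic $x$.

\begin{thm}\label{simple}
{\rm(a)} The series $Z^\kappa_w$ depends only on $B$, on the set of fermionic
colours, and on the net value $m$. We denote it by $Z^\kappa_m$.

{\rm(b)} If $B=0$, then $Z^{\pm\kappa}_w=\prod_x\varphi_x^{\max(\pm m(x),0)}$.

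{\rm(c)} For the datum $X_\g$ and any $m\in\M$, the $q$-character of $L(m)$ is
$mZ^\kappa_m$ evaluated at $y_x=A_x^{-1}$.
\end{thm}

\begin{proof}
{\em Step 1.} Write $M(\Gamma)=M^\kappa(\widehat\Gamma)$. Let $z_v$ be the
first Chern class of the tautological line bundle at $v$, with $z_\infty=0$.
For $v\in\Gamma$, let $Q_v\subset M(\Gamma)$ be the locus where all arrows
leaving $v$ vanish. It is a projective bundle over $M(\Gamma\setminus v)$, with
hyperplane class $z_v$. This correspondence gives maps
$$f_v:H^*(M(\Gamma\setminus v))\to H^*(M(\Gamma)),\qquad
e_v:H^*(M(\Gamma))\to H^*(M(\Gamma\setminus v)).$$
Both projections of $Q_v$ are proper. So these maps are also defined on
$H_c^*$, are adjoint under Poincar\'e duality, and preserve $H_!$. On
polynomials in the Chern classes they are given by
$$f_v\phi=\phi\prod_{v\to v'}(z_{v'}-z_v),\qquad
e_v\phi=\Res_{z_v}\frac{\phi}{\prod_{v'\to v}(z_v-z_{v'})} .$$
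Here and below, $\Res_z$ is the coefficient of $z^{-1}$ after expanding in
non-negative powers of the other variables.

Let $\Gamma\ne\emptyset$. A point of $M_{\rm nil}$ has no oriented cycle of
non-zero arrows, so it has a sink $v\neq\infty$. Hence
$\bigsqcup_v(Q_v\cap M_{\rm nil})\to M_{\rm nil}$ is surjective. The cohomology
of $M_{\rm nil}$ is pure by \eqref{cone}, because $M_{\rm nil}$ is projective
and $M(\Gamma)$ is smooth. By \cite[8.2.5]{De}, pull-back along this surjection
is injective. So $H^*(M(\Gamma))\to\bigoplus_vH^*(Q_v)$ is injective. By the
projective bundle theorem, the maps $e_vz_v^k$ have no common kernel. Dually,
the images of the $z_v^kf_v$ span $H^*_c(M(\Gamma))$. Both properties pass to
$H_!$.

\smallskip
{\em Step 2.} Let $\V_d=H_!(M(\Gamma_d))^\varepsilon$ and
$\V=\bigoplus_d\V_d$. By Step 1 and induction, every element of $\V_d$ has the
form $\Delta_d\phi$. Here $\phi$ is an $\mathfrak S_d$-invariant polynomial,
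and $\Delta_d$ is the product of the Vandermonde determinants of the colours
with $\varepsilon(x)=1$. Put
$$\zeta_{xy}(z,z')=(z'-z)^{a(x,y)-\varepsilon(x)\delta_{xy}},\qquad
\zeta_x^-(z)=(-z)^{w^-(x)},\qquad\zeta_x^+(z)=z^{w^+(x)},$$
and let $x_v$ be the colour of $v$. Up to signs depending on $d$ and $x$,
symmetrizing $f_v$ and restricting $e_v$ gives the following operators on $\V$,
written in terms of $\phi$, for $h\in\C[[z]]$:
\begin{align*}
F_x(h)\phi&=\sum_{v:\,x_v=x}h(z_v)\,\zeta^-_x(z_v)\,\phi\big((z_{v'})_{v'\ne v}\big)
\prod_{v'\ne v}\zeta_{xx_{v'}}(z_v,z_{v'}),\\
E_x(h)\phi&=\Res_z\frac{h(z)\,\phi\big((z_v)_v,z\big)}{\zeta^+_x(z)\prod_v\zeta_{x_vx}(z_v,z)} .
\end{align*}
They raise and lower $d_x$ by one. We have $\V_0=\C$, and Step 1 gives
\begin{equation}\label{star}
\text{for $d\neq0$, $\V_d$ is spanned by images of the $F$'s, and the $E$'s have no common kernel on it.}
\end{equation}
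Put $\psi_x=\zeta_x^-/\zeta_x^+$ and
$R_{xy}(z,z')=\zeta_{xy}(z,z')/\zeta_{yx}(z',z)$. Let $\Psi_x(z)$ act by
multiplication by $\psi_x(z)\prod_vR_{xx_v}(z,z_v)$. Then
\begin{equation}\label{rel}
[E_x(h),F_y(h')]=\delta_{xy}\Res_z\,hh'\Psi_x(z),\qquad
\Psi_x(z)F_y(h)=F_y\big(hR_{xy}(z,\cdot)\big)\Psi_x(z).
\end{equation}
The second relation is clear. For the first, expand $E_x(h)F_y(h')\phi$. In a
term where the distinguished variable $z_v$ of $F_y$ is not the residue
variable $z$, the factor $\zeta_{yx}(z_v,z)$ cancels. These terms add up to
$F_y(h')E_x(h)\phi$. There is one more term if $x=y$, and it is the right hand
side.

\smallskip
{\em Step 3.} Multiply the functions $\zeta$ by invertible power series in
their arguments. This replaces $F_x(h)$ by $\sum_kF_x(hz^k)s_k$ and $E_x(h)$ by
$\sum_ks'_kE_x(hz^k)$, for some symmetric power series $s_k,s'_k$. The sums are
finite on each $\V_d$ because the $z_v$ are nilpotent, and the substitution is
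invertible. So \eqref{star} still holds, and so does \eqref{rel}, by the same
computation. In this way we obtain any family
$$\psi_x=z^{-m(x)}\cdot\text{unit},\qquad R_{xy}=(z-z')^{B(x,y)}\cdot\text{unit}$$
such that $R_{xy}(z,z')R_{yx}(z',z)=1$, and $R_{xx}(0,0)$ is $-1$ for fermionic
and $1$ for bosonic $x$. Indeed, for $x\ne y$ we change only one of
$\zeta_{xy},\zeta_{yx}$. For $x=y$ we use the square root of
$R_{xx}/R_{xx}(0,0)$ with constant term $1$.

By \eqref{star}, $\dim\V_d$ is the rank of the matrix of the scalars obtained
by applying to $1\in\V_0$ a word in the $F$'s of degree $d$ and then a word in
the $E$'s of degree $-d$. These scalars are determined by $(\psi,R)$ through
\eqref{rel}. This proves (a). For (b) with the sign $+$, we may then assume
$a=0$ and $w^\pm=\max(\pm m,0)$. The space $M(\Gamma_d)$ is a product of
projective spaces $\mathbb P^{m(x)-1}$, or is empty, and the formula follows.
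For the sign $-$, reverse all arrows.

For (c), we use the coordinate $u=q^ae^z$ at $x=(i,a)$. We take
$\psi_x=\psi_i(u)$, where $(\psi_i)$ is the loop weight $m$, and
$R_{xy}=R_{ij}(u,u')$. Define
$$x^+_{i,k}=\sum_{x=(i,a)}E_x(u^k),\qquad
x^-_{i,k}=\frac1{q^{r_i}-q^{-r_i}}\sum_{x=(i,a)}F_x(u^k).$$
The sums are finite on each $\V_d$. The $\Psi_x$ with $x$ over $i$ are the
expansions of a single rational function of $u$, whose poles are among the
corresponding points $q^a$. Let $\phi_i^\pm(u)$ be its expansions at $\infty$
and $0$. By \eqref{rel} and the residue theorem, these operators satisfy the
Drinfeld relations
$$[x^+_{i,k},x^-_{j,l}]=\delta_{ij}\frac{\phi^+_{i,k+l}-\phi^-_{i,k+l}}{q^{r_i}-q^{-r_i}},\qquad
\phi^\pm_i(u)x_j^-(u')=R_{ij}(u,u')x_j^-(u')\phi_i^\pm(u).$$
By the Chinese remainder theorem, on a finite sum of spaces $\V_d$ each
$E_x(h)$ is a linear combination of the $x^+_{i,k}$, and each $F_x(h)$ is one
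of the $x^-_{i,k}$. So $\V$ and $L(m)$ are both spanned by the words in the
$x^-$ applied to the highest vector. In both, the linear relations between
these words are detected by the words in the $x^+$, whose values are determined
by the two relations above. Hence $\V\simeq L(m)$, compatibly with the
$\phi_i^\pm$. The loop weight of $\V_d$ is $mA^{-d}$.
\end{proof}

\subsection{Contraction}

For a complex $\mathcal F$ on a cone with vertex $\iota$, let $\sk(\mathcal F)$
be the image of $H^*(\iota^!\mathcal F)\to H^*(\iota^*\mathcal F)$. If
$\mathcal F$ is a sum of shifted simple perverse sheaves, this is the
multiplicity space of the skyscraper sheaf at the vertex. By \eqref{cone},
$H_!(M)$ is $\sk$ of the direct image of $\C_M$.

Fix any stability $\theta$. Let $K$ be $\widehat\Gamma_d$, or $\Gamma_\beta$
with $\beta\ne0$ null. Let $\N(K)$ be the moduli space of semistable
representations. If $K$ has a stable representation, let $J(K)$ be $\sk$ of the
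direct image in $\N_0(K)$ of the intersection complex of $\N(K)$. Otherwise let
$J(K)=0$. We normalize intersection complexes to be $\C$ in degree $0$ on the
smooth locus. Then $J(K)$ lies in even degrees, as it is a summand of the
cohomology of a toric resolution of $\N(K)$.

\begin{defi}
The {\em contracted datum} $D_\theta$ has $\dim J(\Gamma_\beta)^\varepsilon$
colours $c$ with underlying vector $\beta_c=\beta$, for each null $\beta\ne0$.
We put $a(c,c')=a(\beta_c,\beta_{c'})$ and
$\varepsilon(c)\equiv\varepsilon(\beta_c)$ modulo $2$. Functions on $X$ are
evaluated on $c$ through $\beta_c$. A framing $w$ and a vector $d$ of $D$ give
the framing $w[d]=(w^++a(d,\cdot),\,w^-+a(\cdot,d))$ of $D_\theta$, of net
value $m+Bd$.
\end{defi}

In series attached to $D_\theta$ we substitute $y_c=y^{\beta_c}$ whenever they
are compared with series attached to $D$.

\begin{thm}\label{contraction}
If $(\theta,\eta)$ is generic, then
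$$Z^{(\theta,\eta)}_{D,w}=\sum_d\dim J(\widehat\Gamma_d)^\varepsilon\;y^d\,Z^\eta_{D_\theta,w[d]} .$$
\end{thm}

\begin{proof}
Fix $\widehat\Gamma=\widehat\Gamma_e$ and consider the projective morphism
$\pi:M=M^{(\theta,\eta)}(\widehat\Gamma)\to\N(\widehat\Gamma)$. The target is
stratified by the partitions $\K$ of the set of vertices into the supports $K$
of the stable summands. The stratum $\N_\K$ is the product of the stable loci
of the $\N(K)$, and its closure is $\prod_K\N(K)$. Let $\widehat\Gamma/\K$ be
the framed quiver whose vertices are the blocks, and whose arrows are those of
$\widehat\Gamma$ joining distinct blocks. Consider the open set
$$U=\prod_{K\in\K}\Rep(K)^{\rm st}\times\Rep(\widehat\Gamma/\K)\subset\Rep(\widehat\Gamma).$$
A closed set of a point of $U$ has $\theta\le0$, with equality only if it is a
union of blocks. So the points of $U$ are semistable, and their polystable
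degenerations lie in $U$. Hence $U/\!/\mathbb T$ is an open neighbourhood of
$\N_\K$. Moreover, a point of $U$ is $(\theta,\eta)$-stable exactly when its
last component is $\eta$-stable.

Let $\mathbb T_\K\subset\mathbb T$ be the torus of $\widehat\Gamma/\K$. Then
$\prod_K\Rep(K)^{\rm st}$ is a $\mathbb T/\mathbb T_\K$-torsor over $\N_\K$.
Over $U/\!/\mathbb T$, the map $\pi$ is the associated bundle with fibre
$$M^\eta(\widehat\Gamma/\K)\to\N_0(\widehat\Gamma/\K),$$
and $\N_\K$ is the section given by the vertex of the cone.

Apply the decomposition theorem \cite{BBD}. By this local product structure,
the support of every simple summand of $R\pi_*\C_M$ is the closure of a
stratum, and the local system of multiplicities on $\N_\K$ has fibre
$H_!(M^\eta(\widehat\Gamma/\K))$. This local system is canonically constant,
since the structure group is connected. The stabilizer of $\K$ in
$\mathfrak S_e$ acts on the fibre through its permutation of the blocks.
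(Permutations of parallel arrows lie in a connected group of automorphisms, so
they act trivially.) By averaging we make the decomposition
$\mathfrak S_e$-equivariant. Pushing it forward to $\N_0(\widehat\Gamma)$ and
applying $\sk$, we obtain an isomorphism of $\mathfrak S_e$-modules
$$H_!(M)\simeq\bigoplus_\K H_!\big(M^\eta(\widehat\Gamma/\K)\big)\otimes\bigotimes_{K\in\K}J(K).$$
There are no Koszul signs, as all degrees are even.

Suppose that the framed block of $\K$ has vector $d$, and that $n_\beta$ other
blocks have vector $\beta$. The stabilizer of $\K$ is
$\mathfrak S_d\times\prod_\beta(\mathfrak S_\beta\wr\mathfrak S_{n_\beta})$,
and our character restricts to $\mathrm{sgn}^{\varepsilon(\beta)}$ on
$\mathfrak S_{n_\beta}$. The group $\mathfrak S_{n_\beta}$ permutes a basis of
$(J(\Gamma_\beta)^\varepsilon)^{\otimes n_\beta}$, indexed by the ways of giving
colours of $D_\theta$ to these blocks. The formula now follows by Frobenius
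reciprocity.
\end{proof}

\begin{cor}\label{levi}
For any $X'\subset X$, the series $Z^\kappa_m$ is a sum, with non-negative
integer coefficients, of the series $y^dZ^\kappa_{X',\,m+Bd}$.
\end{cor}

\begin{proof}
Take $\theta=0$ on $X'$, $\theta=-1$ elsewhere, and $\eta=\kappa$. A null
$\beta$ is supported on $X'$, and $\N(\Gamma_\beta)=\N_0(\Gamma_\beta)$. A
stable representation with more than one vertex has a non-zero oriented cycle.
The cone is then not a point, so $J(\Gamma_\beta)=0$. Hence $D_\theta=X'$.
\end{proof}

\section{Wall-crossing}\label{wc}

\subsection{Change of stability}

Introduce symbols $\xi^m$ for $m:X\to\Z$, with $\xi^m\xi^{m'}=\xi^{m+m'}$. For a
vector $\beta\ne0$ define a derivation by
$$\partial_\beta(\xi^my^d)=(m+Bd)(\beta)\,\xi^my^{d+\beta}.$$
We have $[\partial_\beta,\partial_\gamma]=B(\gamma,\beta)\partial_{\beta+\gamma}$.
So the operators $\exp(\sum_\beta H_\beta\partial_\beta)$, with arbitrary
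$H_\beta\in\Q$, form a group $\mathcal G$.

\begin{prop}\label{T}
{\rm(a)} For generic $\theta$ there is a unique $T^\theta\in\mathcal G$ such
that $T^\theta(\xi^mZ^\kappa_m)=\xi^mZ^\theta_w$ for every framing $w$, with
net value $m$. Only vectors with connected support occur in $\log T^\theta$.

{\rm(b)} If $(\theta,\eta)$ and $(\theta,\eta')$ are generic, then
$T^{(\theta,\eta')}(T^{(\theta,\eta)})^{-1}$ is obtained from the element
$T^{\eta'}(T^\eta)^{-1}$ for $D_\theta$ by replacing each vector by its
underlying vector. In particular, its logarithm involves only $\theta$-null
vectors.
\end{prop}

\begin{proof}
For $m\le0$ we have $Z^\kappa_m=1$. So $T^\theta(\xi^m)$ is prescribed for
these $m$, and this determines $T^\theta$. The same holds after restricting to
finitely many colours and to vectors of bounded size. It is therefore enough to
prove existence with these restrictions.

We may then take $\theta$ real-valued, and join it to $\kappa$ by a path which
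crosses the finitely many hyperplanes $d^\perp$ one at a time. The two sides of
a crossing point $\theta_0$ are $(\theta_0,\pm\kappa)$. The relevant null
vectors are proportional, so $B=0$ on $D_{\theta_0}$. By Theorems
\ref{contraction} and \ref{simple}(b), the transformation
$$\xi^my^d\mapsto\xi^my^d\prod_c\varphi_c^{(m+Bd)(c)}$$
takes $\xi^mZ_w^{(\theta_0,-\kappa)}$ to $\xi^mZ_w^{(\theta_0,\kappa)}$, where
$c$ runs over the colours of $D_{\theta_0}$. It is the exponential of a
combination of the $\partial_{k\beta_c}$, $k\geq1$. Composing these
transformations and their inverses gives $T^\theta$. The support of a stable
representation is connected, and brackets preserve this property. This proves
(a).

By Theorem \ref{contraction}, both elements in (b) take
$\xi^mZ_w^{(\theta,\eta)}$ to $\xi^mZ_w^{(\theta,\eta')}$ for all $w$. They are
equal by uniqueness.
\end{proof}

\subsection{Periodic data}

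From now on, every datum is obtained from $X_\g$ by contractions for
$\tau$-invariant stabilities and by passing to $\tau$-stable sets of colours.
Each colour has an underlying vector on $X_\g$ with connected support, whose
size we call the {\em degree}. The shift $\tau$ acts freely on the colours. In
bounded degree there are finitely many orbits, and each colour has finitely
many neighbours. Stabilities are $\tau$-invariant, and framings have finite
support in each degree.

Replace vectors and framings by their sums over $\tau$-orbits, and $B$ by
$\overline B(\bar d,\bar d')=\sum_nB(d,\tau^nd')$. A stable representation is
connected, so $Z^\theta_w$ has finitely many terms of each degree and gives a
series $\overline Z{}^\theta_w$. By uniqueness,
$\log T^\theta=\sum H_\beta\partial_\beta$ is $\tau$-invariant. It involves
finitely many orbits in each degree. Taking one $\beta$ in each orbit, put
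$\overline T{}^\theta=\exp(\sum H_\beta\partial_{\bar\beta})$. Since
$\sum_nm(\tau^n\beta)=\overline m(\bar\beta)$, reduction modulo $\tau$
intertwines $T^\theta$ and $\overline T{}^\theta$. So the identities of
Proposition \ref{T} hold for the periodic objects. Modulo degree $>N$,
$\overline T{}^\theta$ depends only on the signs of $\theta$ on the vectors of
degree $\le N$. We now omit the bar on periodic vectors.

\begin{lem}\label{balanced}
Suppose that $\overline B=0$. There are rational numbers $\Omega_d$ such that
the series
$$\Phi(\Sigma,p)=\exp\Big(\sum_{0\ne d\in\Sigma}p(d)\,\Omega_d\,y^d\Big),$$
attached to a set $\Sigma$ of periodic vectors and an integral linear form $p$,
have the following properties.

{\rm(a)} For generic $\theta,\theta'$, the operator
$\overline T{}^{\theta'}(\overline T{}^\theta)^{-1}$ multiplies $\xi^py^d$ by
$$\Phi(\{\theta>0>\theta'\},p)\;\Phi(\{\theta<0<\theta'\},-p).$$

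{\rm(b)} Let $\Sigma$ be the set of null vectors of a stability $\theta$, and
suppose that $p\ge0$ on $\Sigma$. Then
$\Phi(\Sigma,p)=\overline Z{}^\kappa_{D_\theta,w}$ for any framing $w$ of
$D_\theta$ with $w^-=0$ and $\overline{w^+}=p$. In particular its coefficients
are non-negative.
\end{lem}

\begin{proof}
The periodic $\partial_d$ commute. Write
$\log\overline T{}^\theta=-\sum_d\Omega^\theta_d\partial_d$. In bounded degree
we may take $\theta,\theta'$ real-valued and join them by a segment. By
Proposition \ref{T}(b), $\Omega_d^\theta$ can change only at a point of the
segment where $d$ is null. So it depends only on the sign of $\theta(d)$. It is
zero when $\theta(d)<0$, because $T^\kappa=1$. Let $\Omega_d$ be its other
value. This gives (a).

In (b) we have $Z^{-\kappa}_{D_\theta,w}=1$, because $w^-=0$. So the passage
from $-\kappa$ to $\kappa$ for $D_\theta$ multiplies $\xi^p$ by
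$\overline Z{}^\kappa_{D_\theta,w}$. By Proposition \ref{T}(b), it induces the
passage from $(\theta,-\kappa)$ to $(\theta,\kappa)$ for $D$. By (a), the
latter multiplies $\xi^p$ by $\Phi(\Sigma,p)$.
\end{proof}

The framing in (b) need not come from a framing of $D$. This freedom is the
purpose of the contraction.

\section{Theta functions and positivity}\label{theta}

\subsection{Charts}

Elements of $\Lambda_\R=\Lambda\otimes\R$ are $\tau$-invariant stabilities on
$X_\g$. They vanish on the indicator vectors $\delta_k$ of the cycles. A {\em
wall} is a rational hyperplane of $\Lambda_\R$. Every wall is $d^\perp$ for a
periodic vector $d$. A {\em chart} is a finite sequence $\theta$ of elements of
$\Lambda_\R$ which do not all lie on one wall.

Let $\partial_d$ act on $\A$ by $n\mapsto\dv(n)(d)\,n\overline A{}^{-d}$. This
agrees with Section \ref{wc} under $y_x=A_x^{-1}$. For a chart $\theta$ we get
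an $\A_0$-linear ring automorphism
$$T_\theta=\overline T{}^{(\theta,\kappa)}$$
of $\A$, with $T_\theta(n)\in n(1+\A^+)$. We have
$\sigma T_\theta\sigma^{-1}=T_{\sigma\theta}$.

To a sequence $\theta$ of elements of $\Lambda_\R$ we attach a periodic
function $h_\theta$ on the gaps of each line, defined up to a constant by
$$h_\theta(\text{gap over }x)-h_\theta(\text{gap under }x)=\theta(x).$$
For $\theta=\dv(n)$ it is minus the exponent of $n$. Call {\em segment} the
part of a line between two consecutive gaps at which $h_\theta$ attains its
greatest value. A segment is null, and its proper non-empty lower parts have
$\theta<0$. So it has a stable representation, its moduli space is a point, and
it is a colour of $(X_\g)_\theta$. This colour is fermionic, since a segment
with $s$ vertices has $s-1$ arrows. If $\theta$ is a chart, the greatest value
is attained once on each cycle, and the segments are the strings of a cut
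$\bs(\theta)$.

For $\mu\in\widetilde\M$, not necessarily dominant, let
$\widetilde\chi(\mu)\in\A_0$ be the ordinary character of $\widetilde L(\mu)$.
Its weight spaces are finite-dimensional by Theorem \ref{simple}(c).

\begin{defi}
A monomial of $\Mb$ is {\em $\bs$-reduced} if its exponents at the gaps of the
cut $\bs$ vanish. An element of $\A$ is {\em $\bs$-positive up to depth $N$}
if, modulo terms of depth $>N$, it is a finite sum of products
$$n\,\widetilde\chi(\mu_1)\cdots\widetilde\chi(\mu_s)$$
with $n$ an $\bs$-reduced monomial. It is {\em $\bs$-positive} if this holds
for all $N$.
\end{defi}

There is exactly one $\bs$-reduced monomial with a given divisor. Positivity is
preserved by sums, products, limits in $\A$, and by taking components
$f\mapsto f_p$.

\begin{lem}\label{pos}
Suppose that the strings of $\bs$ are colours of a datum. Let $n\in\M$, and let
$w$ be a framing whose net value on each string $S$ is $n(S)$. Then
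$\overline n\,\overline Z{}^\kappa_w$ is $\bs$-positive.
\end{lem}

\begin{proof}
Apply Corollary \ref{levi} to the set $X'$ of strings. By Lemma \ref{strings},
the net value on $X'$ in the term of index $d$ is that of the monomial
$\mu\in\widetilde\M$ obtained from $nA^{-d}$. Let $\lambda\in\widetilde P$ be
the weight of $\mu$. The monomial $\overline A{}^{-\delta_k}$ has divisor zero,
by the skew-symmetry of $\overline B$. By Lemma \ref{strings}, it is
$e^{-\widetilde\alpha_k}$, where $\widetilde\alpha_k$ is the simple root of
$\gt$. So by Theorem \ref{simple}(a),(c), the term of index $d$ contributes a
multiple of
$$\big(\overline n\,\overline A{}^{-d}e^{-\lambda}\big)\,\widetilde\chi(\mu),$$
and the first factor is $\bs$-reduced.
\end{proof}

\begin{cor}\label{modpos}
Let $f$ be the $q$-character of $L(m)$ reduced modulo $\tau$. For every chart
$\theta$, the element $T_\theta f$ is $\bs(\theta)$-positive.
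\end{cor}

\begin{proof}
By Theorem \ref{simple}(c) and Proposition \ref{T}, we have
$T_\theta f=\overline m\,\overline Z{}^{(\theta,\kappa)}_w$ for any $w$ of net
value $m$. Apply Theorem \ref{contraction}, and then Lemma \ref{pos} to each
term.
\end{proof}

\subsection{Crossing one wall}\label{onewall}

Let $\theta_0\in\Lambda_\R$ lie on exactly one wall, and let
$D=(X_\g)_{\theta_0}$. The periodic null vectors span a space of dimension one
modulo the $\delta_k$, and the $\delta_k$ are in the kernel of $\overline B$.
Hence $\overline B=0$ on $D$, and Lemma \ref{balanced} applies.

Let $D^0\subset D$ be the set of segments. There are two cases. Either all
segments are strings, or $h_{\theta_0}$ attains its greatest value twice on one
cycle $k_0$ and once on each of the others. Any further coincidence would put
$\theta_0$ on a second wall.

We begin with the second case. The line $k_0$ is divided into {\em pieces},
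which form two $\tau$-orbits. Call these orbits white and black. Let $\sj(d)$
be the number of white pieces minus the number of black pieces in a vector $d$
of $D^0$. Using only such vectors, put
$$G=\Phi(\{\sj>0\},\sj)\,\Phi(\{\sj<0\},-\sj).$$
This series does not change if the two names are exchanged. Each of the two
orbits of gaps $g$ between pieces determines a cut $\bs_g$.

\begin{lem}\label{split}
For both choices of $g$, the series $\overline Y_gG$ is $\bs_g$-positive.
\end{lem}

\begin{proof}
For null $d$, the divisor of $\overline A{}^{-d}$ vanishes on the pieces. So
every monomial of $G$ has the same exponent at the two gaps $g,g'$. If
$\overline Y_gG$ is $\bs_g$-positive, the reduced monomials $n$ in its
expression therefore have exponent $-1$ at $g'$. Then
$n\overline Y_{g'}/\overline Y_g$ is $\bs_{g'}$-reduced, and $\overline Y_{g'}G$
is $\bs_{g'}$-positive. So it is enough to treat one choice of $g$.

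By \eqref{attach}, each line adjacent to $k_0$ is attached by $B$ to only one
of the two orbits of pieces. This divides the branches of the Dynkin diagram of
$\gt$ at $k_0$ into two sets. The diagram is of type $ADE$, so one of these
sets is empty or consists of a single chain $k_1,\dots,k_s$ attached by its end
$k_1$. We take the corresponding orbit to be the white one, with $s=0$ in the
empty case. Write $\sa_n=\tau^n\sa_0$ for the white pieces. Let $g$ be the gap
under $\sa_0$ and let $m=Y_g$. On $D^0$, the function $m$ is $1$ at $\sa_0$,
$-1$ at the black piece under it, and $0$ elsewhere. Take
$w^\pm=\max(\pm m,0)$.

\smallskip
{\em Step 1: no black piece occurs in $Z^\kappa_m$.} Let $X'$ consist of the
white pieces $\sfc_{0,n}=\sa_n$ and of the strings $\sfc_{j,n}$ on the lines
$k_j$, $1\le j\le s$. We number them so that
\begin{equation}\label{chain}
B(\sfc_{j,n},\sfc_{j+1,n})=B(\sfc_{j+1,n},\sfc_{j,n+1})=1,\qquad
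B(\sfc_{j,n+1},\sfc_{j,n})=1\ \text{ for }j\ge1 .
\end{equation}
Up to skew-symmetry, these are all the non-zero values of $B$ on $X'$. The map
$\sfc_{j,n}\mapsto(s+1-j,4n+2j+1)$ identifies $X'$ with a full subquiver of the
quiver of type $B_{s+1}$ (of type $A_1$ if $s=0$). On it, $m$ agrees with the
highest monomial $Y_{s+1,1}$ of the spin representation. The $q$-character of
that representation is the sum of the $Y_{s+1,1}A^{-d}$ over the sets
\begin{equation}\label{spin}
d=\{\sfc_{j,n}\mid n\ge0,\ 0\le j<\lambda_n\},
\end{equation}
where $\lambda_0>\lambda_1>\cdots$ runs over the strict partitions with parts
at most $s+1$ \cite{KuS,MY}. So, in the notation of the proof of Theorem
\ref{simple}, the non-zero $\V_d$ with $d$ supported on $X'$ are given by
\eqref{spin} and have dimension one. These $d$ have no repeated colour. Hence
each $z_v$ acts on $\V_d$, and it acts by zero because it is nilpotent.

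Let $u_n$ and $o_n$ be the variables at the gaps under and over $\sa_n$. If we
keep only these variables, then
\begin{equation}\label{uo}
m=u_0,\qquad A^{-\sa_n}=u_n^{-1}o_n^{-1},\qquad A^{-\sfc_{1,n}}=o_nu_{n+1}.
\end{equation}
A strict partition with $n$ parts has $n$ or $n-1$ parts greater than one. So
$mA^{-d}$ reduces to $u_n$ or to $o_{n-1}^{-1}$. In both cases $m+Bd\le0$ on
the black pieces. It vanishes on the other colours outside $X'$. Therefore, for
$x\notin X'$, the series $\Psi_x(z)$ has no pole on $\V_d$. By \eqref{rel} and
induction on the size of $d$, all the $E$'s kill $F_x(h)\V_d$. So
$F_x(h)\V_d=0$ by \eqref{star}. By \eqref{star} again, $\V$ is supported on
$X'$.

\smallskip
{\em Step 2.} We compute in the periodic variables $y$ of $D^0$. By Lemma
\ref{balanced}(a),
$$\overline Z{}^\kappa_m=\overline Z{}^{(\sj,\kappa)}_w\,\Phi(\{\sj>0\},\sj),\qquad
\overline Z{}^{(-\sj,\kappa)}_w=\overline Z{}^{(\sj,\kappa)}_w\,G .$$
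Group the vectors with $\sj>0$ according to the ratio of their numbers of black
and white pieces. This writes $\Phi(\{\sj>0\},\sj)$ as a product of series
covered by Lemma \ref{balanced}(b). So both factors of $\overline Z{}^\kappa_m$
have non-negative coefficients and constant term $1$. By Step 1, no black piece
occurs in $\overline Z{}^{(\sj,\kappa)}_w$.

Let $d\ne0$ have no black piece, and suppose that $\widehat\Gamma_d$ has a
$(\sj,\kappa)$-stable representation. No arrow enters $\infty$, so $\Gamma_d$
is closed and $\sj(d)\le0$. Then $d$ has no white piece, and $\infty$ is
isolated, which contradicts stability. Hence
$\overline Z{}^{(\sj,\kappa)}_w=1$ and $G=\overline Z{}^{(-\sj,\kappa)}_w$.

A string of $\bs_g$ on the line $k_0$ consists of a black piece with one arrow
to a white piece under it. It is stable for $-\sj$. So the strings of $\bs_g$
are colours of $(D^0)_{-\sj}$. Theorem \ref{contraction} and Lemma \ref{pos}
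show that $\overline Y_gG$ is $\bs_g$-positive.
\end{proof}

We now return to an arbitrary $\theta_0$ lying on exactly one wall.

\begin{prop}\label{wall}
Let $p\in\Lambda$ lie outside the wall. Put $\bs=\bs(\theta_0,p)$ and
$\bs'=\bs(\theta_0,-p)$. Then $T_{(\theta_0,-p)}T_{(\theta_0,p)}^{-1}$ acts on
$\A_p$ by multiplication by a series $\Phi\in1+\A^+$. If $n$ is the
$\bs$-reduced monomial with divisor $p$, then $n\Phi$ is $\bs'$-positive.
\end{prop}

\begin{proof}
By Proposition \ref{T}(b) and Lemma \ref{balanced}(a), the first assertion
holds with
$$\Phi=\exp\Big(\sum_d|p(d)|\,\Omega_d\,y^d\Big),$$
where $d$ runs over the periodic vectors of $D$. Let $\se$ be the function on
the colours of $D$ which is $0$ on $D^0$ and $1$ elsewhere. Write
$$\Phi=\Phi_0\prod_{\lambda\in\Q\setminus\{0\}}\Phi_\lambda,$$
where $\Phi_0$ collects the vectors with $\se(d)=0$, and $\Phi_\lambda$ those
with $p(d)=\lambda\se(d)\neq0$.

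Fix $\lambda\ne0$ and consider the stability $\theta=\lambda\se-p$ on $D$. On
its null vectors, $|p|$ is the linear form $\mathrm{sgn}(\lambda)p$. By Lemma
\ref{balanced}(b), $\Phi_\lambda=\overline Z{}^\kappa_{D_\theta,w}$, where $w$
vanishes on the colours on which $p$ does. On $D^0$ we have $\theta=-p$. So the
strings of $\bs'$, each made of one or two segments, are null and stable for
$\theta$. They are thus colours of $D_\theta$, and $w$ vanishes on them. By
Lemma \ref{pos}, applied to the monomial $1$, $\Phi_\lambda$ is
$\bs'$-positive.

It remains to consider $n\Phi_0$. If all segments are strings, then $p$
vanishes on $D^0$. So $\Phi_0=1$, and $\bs'=\bs$. Otherwise write $\bs=\bs_g$
and $\bs'=\bs_{g'}$, and let $u$ be the exponent of $n$ at $g'$. We have $u>0$,
because $h_p(g)>h_p(g')$. On $D^0$ we have $p=\pm u\sj$, so $\Phi_0=G^u$ and
$$n\Phi_0=\big(n\overline Y{}_{g'}^{-u}\big)\big(\overline Y_{g'}G\big)^u .$$
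The first factor is $\bs'$-reduced, and the second is $\bs'$-positive by Lemma
\ref{split}.
\end{proof}

\subsection{Theta functions}

Choose a chart $\theta$ and define an $\A_0$-linear operator on $\A$ by
$$\Xi(f)=\sum_{p\in\Lambda}\big(T_{(p,\theta)}f\big)_p .$$
It does not depend on $\theta$. Indeed, by Proposition \ref{T}(b), a change of
$\theta$ changes $T_{(p,\theta)}$ by the exponential of a combination of the
$\partial_d$ with $p(d)=0$. For such $d$ and any $f'$, we have
$(\partial_df')_p=p(d)(\overline A{}^{-d}f')_p=0$, since $\overline B(d,d)=0$.

It follows that $\Xi$ commutes with $\sigma$. Also $\Xi(n)\in n(1+\A^+)$ for
every monomial $n$, so $\Xi$ is invertible. We put
$$\vartheta_p=\Xi^{-1}(n_p).$$
These elements satisfy the hypotheses of Lemma \ref{trace}. The next proof is
the recursion which underlies the broken lines of \cite{GHKK}.

\begin{prop}\label{thetapos}
For every $p\in\Lambda$ and every chart $\theta$, the element
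$T_\theta\vartheta_p$ is $\bs(\theta)$-positive.
\end{prop}

\begin{proof}
Measure the depth from that of $n_p$. We prove by induction on the integer $N$
that $(T_\theta\vartheta_p)_b$ is $\bs(\theta)$-positive up to depth $N$, for
all $\theta$ and all $b\in\Lambda$. This is clear for $N<0$.

The assertion for $N$ depends only on the signs of $\theta$ on the vectors of
degree at most $\max(N,\ell)$. So only finitely many walls matter, and we may
assume that $\theta$ is a point of $\Lambda_\R$ lying on no wall at all.
Consider the ray $\theta+sb$, $s\ge0$. For large $s$ it has the same relevant
signs as $(b,\theta)$. By the definition of $\vartheta_p$,
$$\big(T_{(b,\theta)}\vartheta_p\big)_b=\delta_{b,p}\,n_p .$$
The gaps of $\bs(p,\theta)$ maximize $h_p$, so they minimize the exponent of
$n_p$. Hence $n_p$ is $\bs(p,\theta)$-reduced, and the assertion holds for
large $s$.

Now let $s$ decrease to $0$. Suppose that the ray meets a relevant wall at
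$\theta_0$. Since $\theta$ lies in no proper rational subspace, $\theta_0$ lies
on exactly one wall and $b$ lies outside it. We pass from the chart
$(\theta_0,b)$ to the chart $(\theta_0,-b)$. Let
$f=T_{(\theta_0,b)}\vartheta_p$. A component $f_{b'}$ contributes to the new
component of index $b$ only if $b-b'=\overline Bd$ with $d$ null. In that case
$b'$ and $b$ agree on the null vectors. So they give the same operators, the
same cuts and the same series $\Phi$ in Proposition \ref{wall}. The new
component is
$$\sum_{b'}(f_{b'}\Phi)_b .$$

The component $f_b$ is $\bs(\theta_0,b)$-positive up to depth $N$, by the part
of the ray already treated. The other $f_{b'}$ are so up to depth $N-1$, by
induction, and they are multiplied only by terms of $\Phi$ of depth at least
one. By Proposition \ref{wall}, the sum is $\bs(\theta_0,-b)$-positive up to
depth $N$. After finitely many crossings we reach $\theta$.
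\end{proof}

\subsection{Proof of Theorem \ref{general}}

Let $V=L(m)$ be finite-dimensional, let $f$ be its $q$-character reduced modulo
$\tau$, and let $c_{p',p}$ be as in Lemma \ref{trace}. Take a chart $\theta$
whose first term is $p'$. By the definition of $\Xi$,
$$c_{p',p}\,n_{p'}=\big(T_\theta(f)\,T_\theta(\vartheta_p)\big)_{p'} .$$
The right hand side is $\bs(\theta)$-positive by Corollary \ref{modpos} and
Proposition \ref{thetapos}. The $\bs(\theta)$-reduced monomial with divisor
$p'$ is $n_{p'}$. So, up to any given depth, $c_{p',p}$ is a finite sum of
products of characters $\widetilde\chi(\mu)$.

Let $N$ be the greatest depth of a weight of $V$. By Lemma \ref{trace},
\begin{equation}\label{final}
\sum_{\lambda\in P_\ell}\dim V_\lambda\,e^\lambda\equiv
\sum\wt\big(\widetilde\chi(\mu_1)\cdots\widetilde\chi(\mu_s)\big)
\end{equation}
modulo depth $>N+\ell$, with a finite sum on the right. Discard the products
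whose highest weight has depth $>N+\ell$. All coefficients are non-negative, so
no remaining product has a weight with depth in the interval $(N,N+\ell]$.

Every weight of a tensor product of highest weight modules is joined to the
highest one by a chain of weights which differ by simple roots. A simple root
of $\gt$ changes the depth by some $\ell_i\le\ell$. Hence the remaining
products have no weight of depth $>N$, and \eqref{final} is an equality.
Moreover, all the modules $\widetilde L(\mu_j)$ which occur in it are
finite-dimensional. The direct sum of the corresponding tensor products is the
required module. This proves Theorem \ref{general}, and with it Theorem
\ref{main} and Corollary \ref{dual}. \qed

\section{From twisted to untwisted types}\label{reverse}

Let $r>1$. For the algebra ${}^L\g$, the role of $P'$ is played by
$\bigoplus_ir_i\Z\check\omega_i\subset P^L$. Let ${}^L\Pi:\Z[P^L]\to\Z[P]$ erase
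the weights outside this sublattice and send $r_i\check\omega_i$ to $\omega_i$.

\begin{thm}
For every finite-dimensional $U_t({}^L\ghat)$-module $W$, there is a
finite-dimensional $U_q(\ghat)$-module with character ${}^L\Pi(\chi^L(W))$.
\end{thm}

\begin{proof}
A simple $U_t({}^L\ghat)$-module is a tensor product of spectral shifts of
simple modules whose highest monomials are foldings of elements of
$\widetilde\M$ (see \cite{KKKO}). By Theorem \ref{fold}, it is enough to treat
the image in $\Z[P^L]$ of $\chi(\widetilde L(m))$, for dominant
$m\in\widetilde\M$. We repeat the proof of Theorem \ref{general} with the
quiver $X_{\gt}$ in place of $X_\g$, with $\sigma(k,a)=(k,a+2)$, and with
$$\tau(k,a)=(\nu k,a+2).$$
The characters $\widetilde\chi(\mu)$ are replaced by those of the
$U_q(\ghat)$-modules $L(\mu)$, $\mu\in\M$. The shape of the quiver was used in
three places, which we now check.

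\smallskip
{\em The lattices.} The quotient of $X_{\gt}$ by $\tau$ has one cycle for each
$i\in I$, of length $r_i$, on which $\sigma$ is transitive. So the kernel of
$\dv$ is identified with $P$, and $\sigma-1$ is injective on $\Lambda$. The map
$\wt:\Mb\to P^L$ sends the variables over $i$ to $\check\omega_i$. It has
kernel $(\sigma-1)\Mb$ and sends $e^{\omega_i}$ to $r_i\check\omega_i$. Hence
Lemma \ref{trace} computes ${}^L\Pi$.

\smallskip
{\em The strings.} A cut is one $\tau$-orbit of gaps for each cycle. The
strings over $i$ have length $r_i$, and $\tau$ permutes them simply
transitively. Denote by $(i,a)$ the one with mean height $a$. The next lower
string on the same line is $(i,a-2r_i)$. If $j$ is a short node adjacent to
$i$, the only non-zero values of $B((i,a),\cdot)$ over $j$ are $\pm1$ at
$(j,a\pm r_i)$. If $i$ and $j$ are adjacent long nodes, then by the proof of
\eqref{attach} they are $1$ at $(j,a+c)$ and $-1$ at $(j,a+c-2r)$, for a
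constant $c$. Moving away from the short nodes, we translate the labels over
each long node so that $c=r$. This identifies the strings with $X_\g$, and
gives the analogue of Lemma \ref{strings}.

\smallskip
{\em Step 1 of Lemma \ref{split}.} The cycle which is divided into pieces lies
over a long node $i$. Each long neighbour of $i$ is attached to only one orbit
of pieces.

Suppose that $i$ has no short neighbour. Call black the orbit attached to the
neighbour in the direction of the short nodes. The nodes on the other side of
$i$ form a chain. We use this chain if it is attached to the white orbit, and
put $s=0$ otherwise. Let $X'$ consist of the white pieces
$\sa_n=\tau^{rn}\sa_0$ on one line over $i$, and of the strings on the chain of
lines attached to that line. Then \eqref{chain} and \eqref{uo} hold as before.

Suppose that $i$ has a short neighbour. If $r=2$, all pieces are single
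vertices, and we call black the orbit attached to the long neighbour of $i$, if
there is one. If $r=3$, there is no long neighbour, and we call white the
pieces of length one. Put $\sa_n=\tau^n\sa_0$, and take for $k_1,\dots,k_s$ the
chain of all nodes fixed by $\nu$. Let $\sfc_{j,n}$ be the vertex on the line
$k_j$ whose height exceeds that of $\sa_n$ by $j$. Then \eqref{chain} holds.
Over $i$, the monomial $A^{-\sfc_{1,n}}$ has one variable on each of the $r$
lines. These are $o_n$, $u_{n+1}$ and, if $r=3$, a variable inside a black
piece. So \eqref{uo} holds too.

In both cases $B(X',\cdot)$ vanishes on all colours outside $X'$ other than the
black pieces, and Step 1 goes through. The rest of the proof is unchanged.
\end{proof}

\end{document}
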